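\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Dir}{\slashed{\nabla}}
\newcommand{\dt}{\partial_\tau}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{\textbf{On the formation of quiescent big bang singularities for the Einstein-Dirac system}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Belinskii and Khalatnikov predicted in 1977 that a classical Dirac field stops the oscillations near a cosmological singularity. We prove that this non-oscillatory regime occurs for open sets of Cauchy data, without symmetry, analyticity or a scalar field. For every mass, every cosmological constant and every spacetime dimension $n+1\geq4$, we give an open and spatially local condition on the data under which the past development ends at a quiescent curvature singularity. The condition concerns the complex eigenvalues of the sum of the second fundamental form and the spin density. Every closed oriented three-manifold carries data which satisfy it. Following Zhao and Wu, we treat the derivative of the spinor as an independent unknown whose equation contains no Weyl curvature. We combine this with a harmonic time function and a frame that rotates with the spin.
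\end{abstract}

\section{Introduction}

According to Belinskii, Khalatnikov and Lifshitz \cite{BKL}, a general cosmological singularity in $3+1$ dimensions is oscillatory, and most kinds of matter do not affect this. A scalar field is a known exception \cite{BK73,AR}: it allows convergent, or \emph{quiescent}, behaviour. The stability of quiescent singularities was proved near isotropy by Rodnianski and Speck \cite{RS}, and for all subcritical Kasner exponents by Fournodavlos, Rodnianski and Speck \cite{FRS}. Oude Groeniger, Petersen and Ringstr\"om \cite{OPR} then found a criterion which needs no background solution. Later work has localised these results \cite{BO,Zheng,FG}, obtained complete asymptotics \cite{FGR} and added other matter \cite{AHS}. To our knowledge, every such result in $3+1$ dimensions without symmetry relies on a scalar field or a stiff fluid.

A second exception was proposed by Belinskii and Khalatnikov \cite{BK77}, who argued that a Dirac field removes the oscillations. De Buyl, Henneaux and Paulot \cite{dBHP} supported this by a billiard analysis in all dimensions. Homogeneous models are studied in \cite{Hen,DS}, and \cite{DS} explains that the prediction concerns classical, commuting spinors. For inhomogeneous spacetimes these arguments are formal. Rigorous work on the Einstein-Dirac system includes the local theory \cite{MN,ZW} and the stability of Minkowski space \cite{LMZ}. We know of no earlier proof that the system has an open set of quiescent singularities.

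There are two obstacles. First, the energy-momentum tensor contains $\nabla\psi$, so the direct energy estimate loses a derivative. Second, the spinor is not a perturbation of a known stable singularity. Its energy density is negligible, so the second fundamental form $k$ obeys the \emph{vacuum} Kasner relations in the limit. In $3+1$ dimensions $k$ therefore violates the subcritical condition of \cite{FRS,OPR,FG} at every point. The spinor acts through its stress, which is of leading order and keeps the eigenvectors of $k$ rotating.

We remove the first obstacle with the idea of Zhao and Wu \cite{ZW}, introduced for the characteristic initial value problem. The derivative $\Upsilon$ of the spinor satisfies a Dirac equation in which the Weyl curvature does not appear, so it can be estimated at the same order as the connection. For the second, let $K$ and $S$ be the normalised second fundamental form and spin density. To leading order
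\[
\dt K=-[S,K],\qquad \dt S=0 .
\]
In a frame rotating with $S$, the spatial geometry is driven by the non-symmetric matrix $M=K+S$. Its eigenvalues take the place of the Kasner exponents, and they can be subcritical when those of $K$ are not.

Theorem \ref{thm:main} shows that subcriticality of $M$, near enough to the singularity, leads to a quiescent big bang. The eigenvalues need not be distinct, and the data need not be close to a given solution. Theorem \ref{thm:data} constructs open sets of such data on every closed oriented three-manifold. Corollary \ref{cor} gives the stability of all subcritical massless Bianchi I solutions. Thus the regime predicted in \cite{BK77} exists and is stable. We do not prove the further expectation that other data reach this regime after finitely many bounces.

Several ingredients are borrowed. The rotation mechanism and the homogeneous solutions belong to the physics literature \cite{BK77,Hen,dBHP}. The Fermi-Walker frame, and the combination of low-order transport estimates with crude high-order energy estimates, come from \cite{FRS}. The form of the criterion is modelled on \cite{OPR}. Harmonic slicing goes back to \cite{CBR}, and hyperbolic gauges on shrinking domains were used near the big bang in \cite{BO,FG}. Our construction of data uses the conformal method and oscillations of the type introduced by Nash \cite{Nash}.

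\paragraph{Conventions.}
The signature is $(-,+,\dots,+)$ and $n\geq3$. Frame indices $a,b,c,d$ run over $0,\dots,n$, and $I,J,L,P$ over $1,\dots,n$. Repeated spatial indices are summed. We put $R_{abcd}=g(R(e_a,e_b)e_d,e_c)$ and $R_{bd}=\eta^{ac}R_{abcd}$. The matrices $\gamma^a$ satisfy $\gamma^a\gamma^b+\gamma^b\gamma^a=2\eta^{ab}$, with $\gamma^0$ anti-Hermitian and $\gamma^I$ Hermitian. We write $\bar\psi=i\psi^\dagger\gamma^0$ and $\alpha^I=\gamma_0\gamma^I$. The $\alpha^I$ are Hermitian, and $\alpha^I\alpha^J=\gamma^I\gamma^J$. In a spin frame,
\[
\nabla_a\psi=e_a\psi-\tfrac14\omega_{abc}\gamma^b\gamma^c\psi,\qquad \omega_{abc}=g(\nabla_{e_a}e_b,e_c).
\]
Matrices carry the Frobenius norm. The symbol $*$ denotes a real-bilinear product with constant coefficients, and $\mathcal B_\rho$ is the closed ball of radius $\rho$ about $0\in\mathbb R^n$. All data are smooth.

\subsection{Outline of the article}
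Section \ref{sec:ED} presents the system and the equation for $\Upsilon$. Section \ref{sec:setting} fixes the gauge and treats local existence. The results are stated in Section \ref{sec:main} and proved in Section \ref{sec:analysis}. Appendix \ref{app} derives the evolution equations.

\section{Einstein-Dirac system}\label{sec:ED}

Fix $m,\Lambda\in\mathbb R$ and write $\Dir=\gamma^a\nabla_a$. On a Lorentzian spin manifold of dimension $n+1$ we consider
\begin{equation}\label{ED}
\Dir\psi=m\psi,\qquad R_{ab}-\tfrac12Rg_{ab}+\Lambda g_{ab}=T_{ab}(\psi,\nabla\psi),\qquad
T_{ab}(\psi,\Upsilon)=\Re\big(\bar\psi\gamma_{(a}\Upsilon_{b)}\big).
\end{equation}
The Einstein equation is equivalent to $R_{ab}=\mathcal R_{ab}(\psi,\nabla\psi)$, where
\begin{equation}\label{Ric}
\mathcal R_{ab}(\psi,\Upsilon)=T_{ab}(\psi,\Upsilon)+\frac{2\Lambda-\tr_gT(\psi,\Upsilon)}{n-1}\,g_{ab}.
\end{equation}

The following identity is the covariant form of the Weyl-free equations of \cite{ZW}.

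\begin{lemma}\label{lem:free}
If $\Dir\psi=m\psi$ on any Lorentzian spin manifold, then $\Upsilon_b=\nabla_b\psi$ satisfies
\begin{equation}\label{free}
\Dir\Upsilon_b=m\Upsilon_b+\tfrac12R_{bc}\gamma^c\psi .
\end{equation}
Moreover $\nabla^aT_{ab}(\psi,\nabla\psi)=0$ and $\tr_gT=m\bar\psi\psi$.
\end{lemma}

\begin{proof}
We have $\Dir\Upsilon_b-m\Upsilon_b=\gamma^a[\nabla_a,\nabla_b]\psi=\frac14R_{abcd}\gamma^a\gamma^c\gamma^d\psi$. The totally antisymmetric part of $\gamma^a\gamma^c\gamma^d$ drops out by the first Bianchi identity, and the two traces give \eqref{free}. The divergence identity follows from \eqref{free} and $\nabla^a\nabla_a\psi=(m^2+R/4)\psi$, because $\bar\chi\gamma_b\chi$ is imaginary for every spinor $\chi$. The trace is immediate.
\end{proof}

Consider a spacelike hypersurface with metric $h$, future unit normal $e_0$ and orthonormal frame $e_I$. Let $k_{IJ}=g(\nabla_{e_I}e_0,e_J)$ and $\theta=\tr k$. Let $D$ be the intrinsic connection, so that $D_I\psi=e_I\psi-\frac14\omega_{IJL}\alpha^J\alpha^L\psi$. Then
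\begin{equation}\label{Ups}
\Upsilon_I=D_I\psi+\tfrac12k_{IJ}\alpha^J\psi,\qquad \Upsilon_0=-\alpha^I\Upsilon_I+m\gamma_0\psi .
\end{equation}
The \emph{spin density} is the real antisymmetric matrix
\[
\mathsf S(\psi)_{IJ}=\tfrac14\Im(\psi^\dagger\alpha^I\alpha^J\psi).
\]

\begin{lemma}\label{lem:T}
If $\Dir\psi=m\psi$, then
\begin{align*}
T_{00}&=\mu(\psi):=\Im(\psi^\dagger\alpha^ID_I\psi)-m\bar\psi\psi,\\
T_{0I}&=\mathcal J_I(\psi):=-\Im(\psi^\dagger D_I\psi)-D_J\mathsf S(\psi)_{IJ},\\
T_{IJ}&=[\mathsf S(\psi),k]_{IJ}+\Im(\psi^\dagger\alpha_{(I}D_{J)}\psi).
\end{align*}
\end{lemma}

\begin{proof}
Use $\bar\psi\gamma_0=i\psi^\dagger$ and $\bar\psi\gamma_I=-i\psi^\dagger\alpha^I$, and insert \eqref{Ups}. Hermitian matrices have real expectation values. This removes $k$ from $T_{00}$, and both $k$ and $m$ from $T_{0I}$, leaving
$T_{0I}=-\frac12\Im\psi^\dagger(D_I\psi+\alpha^I\alpha^JD_J\psi)$.
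For $I\neq J$ the matrix $\alpha^I\alpha^J$ is anti-Hermitian, so the terms with $J\neq I$ sum to $-D_J\mathsf S_{IJ}$. In $T_{IJ}$, the contribution of $k$ is $\mathsf Sk+(\mathsf Sk)^T=[\mathsf S,k]$.
\end{proof}

\emph{Initial data} are triples $(h,k,\psi)$ satisfying the constraints
\begin{equation}\label{con}
R_h+\theta^2-|k|^2=2\mu(\psi)+2\Lambda,\qquad \dv k-d\theta=\mathcal J(\psi).
\end{equation}

\section{Basic geometric setting, normalised variables and the formulation of the Cauchy problem}\label{sec:setting}

\subsection{Basic geometric setting}
We use a time function $\tau$ which increases towards the \emph{past}, and require
\begin{equation}\label{gauge}
g=-N^2d\tau^2+h_\tau,\qquad \Box_g\tau=0,\qquad e_0=-N^{-1}\dt,\qquad \omega_{0IJ}=0 .
\end{equation}
The second condition is equivalent to $e_0N=\theta N$. The last says that the frame $e_I$ is Fermi-Walker transported. The initial lapse is an arbitrary positive function; when $\theta>0$ the natural choice is $N=1/\theta$.

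Any spacetime can be put in this gauge near a compact spacelike hypersurface. One solves the linear equation $\Box_g\tau=0$ with $\tau=0$ and $e_0\tau=-1/N$ on the hypersurface, and transports the coordinates and the spin frame along the normals.

\subsection{Normalised variables and equations}
In spatial coordinates $x^i$ define
\begin{gather*}
E_I=Ne_I=E_I^i\partial_i,\qquad K=Nk,\qquad \Omega_{IJL}=N\omega_{IJL},\qquad A_I=e_IN,\\
B_J=A_J+\Omega_{LJL},\qquad \mathsf C_{IJL}=\Omega_{IJL}-\Omega_{JIL},\qquad
\Psi=N^{1/2}\psi,\qquad Y_a=N^{3/2}\Upsilon_a,\\
S=\mathsf S(\Psi),\qquad M=K+S .
\end{gather*}
The pairs $(\Omega,B)$ and $(\mathsf C,A)$ determine each other linearly. We group the unknowns as
\[
Z=(N,E,\Omega,B),\qquad V=(Z,K,\Psi),\qquad U=(V,Y).
\]
They take values in real vector spaces, with $K$ symmetric and $\Omega$ antisymmetric in its last two indices. We use the Euclidean norm
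\[
|U|^2=N^2+|E|^2+\tfrac12|\Omega|^2+|B|^2+|K|^2+|\Psi|^2+|Y|^2 .
\]
By \eqref{Ups}, the data, the frame and the lapse determine $U$ on the initial hypersurface.

An \emph{error term}, written $\mathcal F$, is a polynomial in $V$ and its first spatial derivatives $\partial V$, with constant coefficients, in which every monomial has an undifferentiated factor from $Z$ and at most one differentiated factor. For a real $n\times n$ matrix $M$, define operators on scalars, vectors, and tensors antisymmetric in $IJ$:
\begin{gather*}
\mathcal L_0(M)=-\tr M,\qquad \mathcal L_1(M)=M-(\tr M)\mathrm{Id},\\
(\mathcal L_2(M)\mathsf C)_{IJL}=M_{IP}\mathsf C_{PJL}+M_{JP}\mathsf C_{IPL}-\mathsf C_{IJP}M_{PL}-(\tr M)\mathsf C_{IJL}.
\end{gather*}

\begin{proposition}\label{prop:eq}
A solution of \eqref{ED} in the gauge \eqref{gauge} has the following properties.

\emph{(i)} It satisfies a system
\begin{equation}\label{SH}
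\dt U=\mathbb A^IE^i_I\partial_iU+\mathcal P(U).
\end{equation}
The matrices $\mathbb A^I$ are constant and symmetric, and vanish on the components $N,E$. The polynomial $\mathcal P$ has degree at most three, depends only on $n,m,\Lambda$, and has $\mathcal P(0)=0$. The variable $E$ enters $\mathcal P$ only through its own equation below.

\emph{(ii)} The components of $Z$ satisfy
\begin{equation}\label{transport}
\begin{aligned}
\dt N&=\mathcal L_0(K)N,&\qquad \dt A&=\mathcal L_1(K)A+E*\partial K,\\
\dt E&=\mathcal L_1(K)E,& \dt\mathsf C&=\mathcal L_2(K)\mathsf C+E*\partial K .
\end{aligned}
\end{equation}

\emph{(iii)} We have
\begin{equation}\label{lead}
\dt\Psi=\mathcal F,\qquad \dt K=-[S,K]+\mathcal F,\qquad Y=K*\Psi+\mathcal F,\qquad (\tr K)^2-|K|^2=\mathcal F .
\end{equation}
\end{proposition}

The proof is in Appendix \ref{app}.

\begin{remark}
The equation for $K$ contains $\Psi*Y$, which involves one derivative of the spinor. By Lemma \ref{lem:free}, the equation for $Y$ contains no derivative of $K$, $\Omega$ or $B$. This is why \eqref{SH} closes as a first-order symmetric hyperbolic system.
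\end{remark}

\subsection{The formulation of the Cauchy problem}
Given $\sigma\in(0,\frac14]$, put
\[
\rho(\tau)=1+e^{-\sigma\tau},\qquad \mathcal S_\tau=\mathcal B_{\rho(\tau)},\qquad
\mathcal D_{\tau_*}=\{(\tau,x):0\leq\tau<\tau_*,\ x\in\mathcal S_\tau\}.
\]
Causal curves satisfy $|dx/d\tau|\leq|E|$. Hence the lateral boundary of $\mathcal D_{\tau_*}$ is spacelike where $|E|<|\rho'|$.

Local existence on closed manifolds is known; see \cite{MN} for $\Lambda=0$. We include a proof of the form we need.

\begin{proposition}\label{prop:local}
\emph{(i)} Initial data and a lapse on a closed spin manifold $\Sigma$ have a smooth development in the gauge \eqref{gauge} on $[0,\tau_1]\times\Sigma$, for some $\tau_1>0$.

\emph{(ii)} Initial data and a lapse on $\mathcal S_{\tau_0}$ with $|E|<|\rho'(\tau_0)|$ have such a development on $\{\tau_0\leq\tau\leq\tau_1,\ x\in\mathcal S_\tau\}$, for some $\tau_1>\tau_0$.

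\emph{(iii)} A solution on $[0,\tau_*)\times\Sigma$ or on $\mathcal D_{\tau_*}$, with $\tau_*<\infty$, extends smoothly beyond $\tau_*$ if all spatial derivatives of $U$ are bounded. On $\Sigma$ this refers to a finite atlas. On $\mathcal D_{\tau_*}$ we also assume $|E|\leq|\rho'|/2$.
\end{proposition}

\begin{proof}
In case (ii), extend the fields and the lapse smoothly to a torus $\Sigma$. In both cases the constraints then hold on an open set $\mathcal O\subset\Sigma$, which is $\Sigma$ or the interior of the ball.

Put $\hat g=-dt^2+h$. For $g$ near $\hat g$, identify the spinor bundles by the map $(\hat g^{-1}g)^{-1/2}$, which involves no derivative of $g$. Let $H_a=g_{ab}g^{cd}(\Gamma^b_{cd}-\hat\Gamma^b_{cd})$ and $H_{ab}=\nabla_{(a}H_{b)}$. For independent unknowns $g,\psi,\Upsilon$, consider
\[
R_{ab}-H_{ab}=\mathcal R_{ab}(\psi,\Upsilon),\qquad \Dir\psi=m\psi,\qquad
\Dir\Upsilon_b=m\Upsilon_b+\tfrac12\mathcal R_{bc}(\psi,\Upsilon)\gamma^c\psi .
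\]
The first equation is a quasilinear wave equation for $g$, and the others contain at most first derivatives of $g$. So the system is symmetric hyperbolic in $(g,\partial g,\psi,\Upsilon)$, and smooth data have a smooth local solution \cite[Ch.~16]{Taylor}. At $t=0$ take $g=\hat g$, define $\Upsilon$ by \eqref{Ups}, and choose $\partial_tg$ so that the second fundamental form is $k$ and $H_a=0$.

Set $\Xi_b=\Upsilon_b-\nabla_b\psi$ and $\xi=\nabla^b\Xi_b$. Write $\equiv$ for equality modulo linear expressions in $H,\nabla H,\Xi,\xi$ with smooth coefficients. Lemma \ref{lem:free} gives
\[
\Dir\Xi_b=m\Xi_b-\tfrac12H_{bc}\gamma^c\psi\equiv0 .
\]
The contracted Bianchi identity and $\nabla^aT_{ab}(\psi,\nabla\psi)=0$ give
\[
\Box H_b+R_b{}^cH_c=-2\nabla^aT_{ab}(\psi,\Xi)\equiv-\Re(\bar\psi\Dir\Xi_b+\bar\psi\gamma_b\xi)\equiv0 .
\]
Taking the divergence of the equation for $\Xi$, we then obtain
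\[
\Dir\xi\equiv-\tfrac12(\nabla^bH_{bc})\gamma^c\psi\equiv-\tfrac14\nabla_c(\dv H)\gamma^c\psi,
\qquad\text{so}\qquad \Dir\big(\xi+\tfrac14(\dv H)\psi\big)\equiv0 .
\]
Thus $(H,\nabla H,\Xi,\xi+\frac14(\dv H)\psi)$ solves a homogeneous linear symmetric hyperbolic system which propagates within the light cones of $g$.

On $\mathcal O$ we have $H=0$ and $\Xi=0$. The constraints give $H_{0a}-\frac12(\dv H)g_{0a}=0$, hence $\nabla H=0$ there. Then $\Dir\Xi=0$ on $\mathcal O$, so $\nabla\Xi=0$ and $\xi=0$. All these quantities therefore vanish on the domain of dependence of $\mathcal O$, and \eqref{ED} holds there.

Now pass to the gauge \eqref{gauge}. This proves (i). It proves (ii) as well, since $|E|<|\rho'|$ for a short time, so that the region lies in the closure of the domain of dependence.

For (iii), equation \eqref{SH} bounds all time derivatives, so $U$ is smooth up to $\tau_*$. By the linear equations \eqref{transport}, $N$ stays positive and $E$ stays a frame. Apply (i) or (ii) to the limiting data. Both solutions satisfy \eqref{SH} and agree at $\tau_*$. Hence all their derivatives agree there, and they join smoothly.
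\end{proof}

\section{Main theorems and the strategy of proof}\label{sec:main}

\subsection{The subcritical condition and the norms}
For a real matrix $M$ with complex eigenvalues $q_1,\dots,q_n$, define
\[
\gap(M)=\tr M-\max_{I\neq J,\,L}\Re(q_I+q_J-q_L).
\]
This is a continuous function of $M$. We call $M$ \emph{subcritical} if $\gap(M)>0$. For symmetric $M$ this is the condition of \cite{DHS,FRS}.

\begin{lemma}\label{lem:gap}
\emph{(i)} If $M$ is subcritical, all eigenvalues of $\mathcal L_0(M),\mathcal L_1(M),\mathcal L_2(M)$ have real part at most $-\gap(M)$.

\emph{(ii)} For every $n\geq3$ there are a symmetric $K$ and a spinor $\Psi\neq0$ such that $\tr K=|K|=1$ and $K+\mathsf S(\Psi)$ is subcritical.

\emph{(iii)} Let $n=3$, let $K$ be symmetric with $\tr K=|K|=1$, and let $S_{IJ}=\epsilon_{IJL}j_L$. Then $K+S$ is subcritical if and only if
\[
0<\det K+K(j,j)<|j|^2 .
\]
In that case $[S,K]\neq0$.
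\end{lemma}

\begin{proof}
(i) Triangularising $M$, we see that the eigenvalues of $\mathcal L_2$ are $q_I+q_J-q_L-\tr M$ with $I<J$. Taking $L=J$ in the definition gives $\Re q_I-\tr M\leq-\gap(M)$. Summing over $I$ gives $\tr M\geq\gap(M)$.

(ii) Let $K=\frac1n\mathrm{Id}+\mathrm{diag}(b,-b,0,\dots,0)$ with $b=\sqrt{(n-1)/(2n)}$. Let $\Psi$ be an eigenvector of $\alpha^1\alpha^2$ with $|\Psi|^2>4b$. Then $|S_{12}|=|\Psi|^2/4>b$. For $I\leq2<J$ we have $S_{IJ}=0$, because $\alpha^I\alpha^J$ anticommutes with $\alpha^1\alpha^2$. So $M-\frac1n\mathrm{Id}$ is the direct sum of an antisymmetric block and a block with eigenvalues $\pm i(S_{12}^2-b^2)^{1/2}$. Hence every $\Re q_I$ equals $1/n$, and $\gap(M)=1-1/n$.

(iii) Here $\gap(M)=2\min_I\Re q_I$. The characteristic polynomial of $M$ is
$q^3-q^2+|j|^2q-(\det K+K(j,j))$,
so the Routh-Hurwitz criterion gives the equivalence. If $[S,K]=0$, the numbers $\Re q_I$ are the eigenvalues $p_I$ of $K$. These are not all positive, since $\sum_{I<J}p_Ip_J=0$.
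\end{proof}

For example, let $p_1<0<p_2\leq p_3$ be any non-flat vacuum Kasner exponents, and let $j$ point along the third axis. The condition in (iii) becomes $|j|^2>|p_1p_2|$.

The norms $C^j$ and $H^r$ are the usual ones for the components in the coordinates $x^i$, with $\|f\|^2_{H^r}=\sum_{|\beta|\leq r}\|\partial^\beta f\|^2_{L^2}$. Initial data on $\mathcal B_2$, with a spin frame and a lapse, are \emph{$(\sigma,\Delta_\star,s,\eps)$-admissible} if on $\mathcal B_2$
\begin{equation}\label{adm}
|K|+|\Psi|<\Delta_\star,\qquad \gap(M)>5\sigma,\qquad |Z|<\eps,\qquad \|U\|_{H^s(\mathcal B_2)}<\eps^{-1}.
\end{equation}
For $N=1/\theta$, the third condition says that the mean curvature is large compared with the spatial frame and connection, and that $e_I\log\theta$ is small compared with $\theta$.

Data and a lapse on a closed spin manifold are \emph{admissible} if \eqref{adm} holds in finitely many charts $\mathcal B_2$, each with a spin frame, whose subsets $\mathcal B_{1/2}$ cover the manifold.

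\subsection{Main theorems and strategy of proof}

\begin{theorem}[Formation of quiescent singularities]\label{thm:main}
Let $n\geq3$, $m,\Lambda\in\mathbb R$, $\sigma\in(0,\frac14]$ and $\Delta_\star>0$. There are $s\in\mathbb N$ and $\eps_\star>0$, depending only on these numbers, with the following property. All $(\sigma,\Delta_\star,s,\eps)$-admissible data on $\mathcal B_2$ with $\eps\leq\eps_\star$ have a unique smooth development on $\mathcal D_\infty$ in the gauge \eqref{gauge}. It satisfies:

\emph{(a)} There are smooth fields $K_\infty,\Psi_\infty$ on $\mathcal B_1$ such that, with $S_\infty=\mathsf S(\Psi_\infty)$, for every $j$
\[
\|Z\|_{C^j(\mathcal B_1)}+\|\Psi-\Psi_\infty\|_{C^j(\mathcal B_1)}
+\|K-e^{-\tau S_\infty}K_\infty e^{\tau S_\infty}\|_{C^j(\mathcal B_1)}\leq C_je^{-\sigma\tau}.
\]
Moreover $\tr K_\infty=|K_\infty|>0$ and $\gap(K_\infty+S_\infty)\geq4\sigma$.

\emph{(b)} The function $N^4R_{abcd}R^{abcd}$ converges uniformly on $\mathcal B_1$ to a positive smooth function. In particular, the Kretschmann scalar tends uniformly to $+\infty$.

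\emph{(c)} Every past-inextendible causal curve starting from $\{0\}\times\mathcal B_{1/2}$ stays over $\mathcal B_1$, reaches $\tau=\infty$ and has a limiting position $x$. If it is a geodesic, it is incomplete.

\emph{(d)} If the data are admissible on a closed spin manifold $\Sigma$, with these constants, the solution exists on $[0,\infty)\times\Sigma$ and \emph{(a)--(c)} hold in each chart. It is globally hyperbolic and has no $C^2$ extension to the past.
\end{theorem}

\begin{remark}
The eigenvalues of $K_\infty+S_\infty$ satisfy $\sum q_I^2+|S_\infty|^2=(\sum q_I)^2$. This is the Kasner relation with a scalar field, with $|S_\infty|$ in place of the scalar momentum. For $n=3$, Lemma \ref{lem:gap} shows that $[S_\infty,K_\infty]\neq0$ everywhere. So the principal directions of expansion never stop rotating relative to the Fermi-Walker frame.
\end{remark}

\begin{theorem}[Open sets of data]\label{thm:data}
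Let $\Sigma$ be a closed manifold of dimension $n\geq3$ with a spin structure induced by a global frame. This includes every closed oriented three-manifold, with any spin structure. For all $m,\Lambda\in\mathbb R$, the solutions of \eqref{con} on $\Sigma$ contain a non-empty $C^\infty$-open subset to which Theorem \ref{thm:main}(d) applies. This subset contains data whose metric has no nonzero conformal Killing field.
\end{theorem}

For $m=\Lambda=0$, each constant pair $(K,\Psi)$ with $\tr K=|K|=1$ gives a Bianchi I solution on $(0,\infty)\times\mathbb T^n$:
\begin{equation}\label{BI}
e_0=\partial_t,\qquad e_I=(t^{S}t^{-M})_{Ii}\,\partial_i,\qquad k=t^{-1}\,t^{S}Kt^{-S},\qquad \psi=t^{-1/2}\Psi .
\end{equation}
Indeed, $\partial_te_I=-k_{IJ}e_J$, $\partial_tk+\theta k=[\mathsf S(\psi),k]$, $\partial_t\psi=-\frac12\theta\psi$ and $\theta^2=|k|^2$. By Lemma \ref{lem:T} and \eqref{ADM}, these are the field equations for spatially constant fields.

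\begin{corollary}[Stability]\label{cor}
Suppose that $M$ is subcritical in \eqref{BI}. There is $s$ such that all data sufficiently close in $H^{s+1}\times H^s\times H^{s+1}$ to the data $(h,k,\psi)$ of \eqref{BI} at $t=1$ develop a singularity as in Theorem \ref{thm:main}.
\end{corollary}

\noindent\textbf{Strategy of proof.}
We assume that $K,\Psi$ are bounded, that $Z$ decays, and that a high Sobolev norm grows at most at a fixed exponential rate. Interpolation then makes the error terms integrable in time. In the rotating frame $M$ is almost constant, and \eqref{transport} improves the decay of $Z$.

The energy estimate for \eqref{SH} must give a growth rate independent of the number of derivatives. This is possible because $K\mapsto[S,K]$ is skew, so that $\partial K$ grows only linearly in $\tau$. A continuity argument concludes the proof.

\section{Main analysis}\label{sec:analysis}

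\subsection{Preliminaries and bootstrap assumptions}
We use the standard interpolation and product inequalities \cite[Ch.~13]{Taylor}. They hold uniformly on balls with radius in $[1,2]$:
\begin{align}
\|f\|_{C^j}&\leq C_r\|f\|_{C^0}^{1-\frac{j}{r-n}}\|f\|_{H^r}^{\frac j{r-n}}, &&0\leq j<r-n,\label{I1}\\
\|f\|_{H^j}&\leq C_r\|f\|_{L^2}^{1-\frac jr}\|f\|_{H^r}^{\frac jr}, &&0\leq j\leq r,\label{I2}\\
\Big\|\prod_{l=1}^p\partial^{\beta_l}f_l\Big\|_{L^2}&\leq C_r\sum_{l=1}^p\|f_l\|_{H^r}\prod_{l'\neq l}\|f_{l'}\|_{C^0},
&&\textstyle\sum_l|\beta_l|\leq r,\ p\leq3.\label{I3}
\end{align}

Put $\lambda=\eps^{-1}e^\tau$. Let $\hat U$ be $U$ with $E$ replaced by $\hat E=\lambda^{2\sigma}E$. By Proposition \ref{prop:eq}(i),
\begin{equation}\label{SHhat}
\dt\hat U=\lambda^{-2\sigma}\mathbb A^I\hat E_I^i\partial_i\hat U+\hat{\mathcal P}(\hat U),
\end{equation}
where $\hat{\mathcal P}$ is $\mathcal P$ with $2\sigma\hat E$ added to the $E$-component. The polynomial $\hat{\mathcal P}$ does not depend on $\eps$ or $\tau$.

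We choose the constants in the following order.
\begin{enumerate}
\item Choose $\Delta_1$ such that $|\hat U|\leq\Delta_1$ whenever $|K|+|\Psi|\leq\Delta_\star+1$, $|Z|\leq1$, $|\hat E|\leq1$ and $|Y-K*\Psi|\leq1$. The product here is the one in \eqref{lead}.
\item Put $\kappa=4+\sup_{|u|\leq\Delta_1}\|D\hat{\mathcal P}(u)\|$, using the operator norm.
\item Choose $s\geq2n$ such that $2(\kappa+1)/(s-n)\leq\sigma/4$.
\item Take $\eps_\star<1$ small enough for the finitely many requirements below.
\end{enumerate}
Until the end of Section \ref{sec:energy}, $C$ depends only on $n,m,\Lambda,\sigma,\Delta_\star,s$, and $C_r$ may depend on $r$ as well. Neither depends on $\eps$ or $\tau_*$. Norms are taken over $\mathcal S_\tau$.

Consider a solution on $\mathcal D_{\tau_*}$ with admissible data, and assume
\begin{equation}\label{boot}
|K|+|\Psi|\leq\Delta_\star+1,\qquad |Z|\leq\lambda^{-3\sigma},\qquad \|U\|_{H^s}\leq\lambda^\kappa .
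\end{equation}
These hold strictly at $\tau=0$. For small $\eps$ they imply $|E|\leq|\rho'|/2$. The balls $\mathcal S_\tau$ shrink, so we may integrate along lines of constant $x$ starting from $\tau=0$.

\subsection{Estimates of lower-order derivatives}

\begin{proposition}\label{prop:err}
Under \eqref{boot},
\[
\|V\|_{C^2}\leq C\lambda^{\sigma/4},\qquad \|Z\|_{C^2}\leq C\lambda^{-11\sigma/4},
\]
and the error terms in \eqref{lead} satisfy $\|\mathcal F\|_{C^1}\leq\lambda^{-2\sigma}$.
\end{proposition}

\begin{proof}
The first two bounds follow from \eqref{I1} with $j=2$, $r=s$, and the choice of $s$. A monomial of $\mathcal F$ or $\partial\mathcal F$ is a bounded factor times one of
\[
Z,\quad \partial Z,\quad Z\,\partial V,\quad \partial Z\,\partial V,\quad Z\,\partial V\,\partial V,\quad Z\,\partial^2V .
\]
Each is at most $C\lambda^{-5\sigma/2}$. Since $\lambda\geq\eps^{-1}$, the factor $\lambda^{-\sigma/2}$ absorbs the constant.
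\end{proof}

\begin{proposition}\label{prop:K}
Let $\ell(\tau)=\eps^{-1/(s-n)}(1+\tau)$. Under \eqref{boot},
\[
|K|+|\Psi|\leq\Delta_\star+\tfrac12,\qquad |\hat U|\leq\Delta_1,\qquad \|\hat U\|_{C^1}\leq C\ell .
\]
\end{proposition}

\begin{proof}
Since $S$ is antisymmetric, $[S,X]$ is orthogonal to $X$ for every matrix $X$. By \eqref{lead}, $|K|$ and $|\Psi|$ therefore change by at most $\int_0^\infty\lambda^{-2\sigma}d\tau=\eps^{2\sigma}/(2\sigma)$. This gives the first bound. The second follows from Proposition \ref{prop:err} and the definition of $\Delta_1$.

By \eqref{adm} and \eqref{I1}, $\|V(0)\|_{C^1}\leq C\eps^{-1/(s-n)}$. Differentiating \eqref{lead} gives
\[
\dt\partial_i\Psi=\partial_i\mathcal F,\qquad \dt\partial_iK=-[S,\partial_iK]-[\partial_iS,K]+\partial_i\mathcal F .
\]
The first equation yields $|\partial\Psi|+|\partial S|\leq C\eps^{-1/(s-n)}$. In the second, the first commutator does not change $|\partial_iK|$, so $|\partial K|\leq C\ell$. Then $|\partial Y|\leq C\ell$ by \eqref{lead}. Finally, $\|\lambda^{2\sigma}Z\|_{C^1}\leq C$ by Proposition \ref{prop:err}.
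\end{proof}

\begin{proposition}\label{prop:Z}
Under \eqref{boot}, $|Z|\leq\frac12\lambda^{-3\sigma}$ and $\gap(M)\geq4\sigma$.
\end{proposition}

\begin{proof}
Fix $x$, and define $Q(\tau)\in SO(n)$ by $\dt Q=-SQ$ and $Q(0)=\mathrm{Id}$. A tilde means that $Q^T$ is applied to every frame index; for example $\tilde K=Q^TKQ$ and $\tilde A=Q^TA$. We only differentiate $Q$ in time. We have
\[
\dt\tilde K=Q^T(\dt K+[S,K])Q,\qquad \dt\tilde S=Q^T(\dt S)Q .
\]
By \eqref{lead} and Proposition \ref{prop:err}, both are bounded by $C\lambda^{-2\sigma}$. Hence
\begin{equation}\label{Mconst}
|\tilde M(\tau)-M(0)|\leq C\eps^{2\sigma}.
\end{equation}
The function $\gap$ is invariant under conjugation and uniformly continuous on bounded sets. So $\gap(M)\geq4\sigma$ for small $\eps$.

Differentiating $Q^T$ adds the action of $S$ on each frame index. On the last index of $\mathsf C$ this action is $S_{LP}\mathsf C_{IJP}=-\mathsf C_{IJP}S_{PL}$. Also $\tr S=0$. Thus rotation replaces $K$ by $\tilde M$ in each operator of \eqref{transport}:
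\begin{align*}
\dt N&=\mathcal L_0(\tilde M)N,& \dt\tilde A&=\mathcal L_1(\tilde M)\tilde A+O(|E||\partial K|),\\
\dt\tilde E&=\mathcal L_1(\tilde M)\tilde E,& \dt\tilde{\mathsf C}&=\mathcal L_2(\tilde M)\tilde{\mathsf C}+O(|E||\partial K|).
\end{align*}

The matrix $M(0)$ lies in a compact set, determined by $\Delta_\star$ and $\sigma$, on which $\gap\geq5\sigma$. By Lemma \ref{lem:gap}(i), one fixed contour in $\{\Re z\leq-9\sigma/2\}$ encloses the spectra of all the operators $\mathcal L_j(M(0))$. By compactness, their resolvents are uniformly bounded on it. Cauchy's formula gives
\[
\|e^{\tau\mathcal L_j(M(0))}\|\leq Ce^{-9\sigma\tau/2}.
\]
By \eqref{Mconst} and Gr\"onwall's inequality, for small $\eps$ the propagator of $\mathcal L_j(\tilde M)$ from $\tau'$ to $\tau\geq\tau'$ has norm at most $Ce^{-4\sigma(\tau-\tau')}$.

As $4\sigma\leq1$, we first get $N+|E|\leq C\eps e^{-4\sigma\tau}\leq C\lambda^{-4\sigma}$. Hence $|E||\partial K|\leq C\lambda^{-15\sigma/4}$, and Duhamel's formula gives
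\[
|A|+|\mathsf C|\leq C\lambda^{-4\sigma}+C\int_0^\tau e^{-4\sigma(\tau-\tau')}\lambda(\tau')^{-15\sigma/4}d\tau'\leq C\lambda^{-15\sigma/4}.
\]
So $|Z|\leq C\eps^{3\sigma/4}\lambda^{-3\sigma}$, which proves the claim.
\end{proof}

\subsection{Energy estimates}\label{sec:energy}

\begin{proposition}\label{prop:energy}
Let $\mathcal E_r(\tau)=\|\hat U\|_{H^r(\mathcal S_\tau)}$. Under \eqref{boot}, for every $r\geq s$,
\begin{equation}\label{energy}
\mathcal E_r(\tau)\leq C_r\big(\mathcal E_r(0)+\eps^{-r/(s-n)}\big)e^{(\kappa-1)\tau}.
\end{equation}
In particular, $\|U\|_{H^s}\leq\frac12\lambda^\kappa$.
\end{proposition}

\begin{proof}
For any smooth $u$, the symmetry of $\mathbb A^I$ gives
\begin{align*}
\frac{d}{d\tau}\int_{\mathcal S_\tau}|u|^2={}&2\int_{\mathcal S_\tau}\langle u,\dt u-\mathbb A^IE^i_I\partial_iu\rangle
-\int_{\mathcal S_\tau}(\partial_iE_I^i)\langle u,\mathbb A^Iu\rangle\\
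&+\int_{\partial\mathcal S_\tau}\Big(\rho'|u|^2+\frac{x^i}{|x|}E^i_I\langle u,\mathbb A^Iu\rangle\Big).
\end{align*}
The boundary integrand is nonpositive for small $\eps$, because $\rho'=-\sigma e^{-\sigma\tau}$ and $|E|\leq\eps^{3\sigma}e^{-3\sigma\tau}$. Also $|\partial E|\leq C\lambda^{-2\sigma}$.

Apply this with $u=\partial^\beta\hat U$, $|\beta|\leq r$, and use \eqref{SHhat}. Three kinds of terms arise.

\emph{Transport commutators.} These are sums of terms $\lambda^{-2\sigma}\partial^{\beta_1}(\partial\hat E)*\partial^{\beta_2}(\partial\hat U)$ with $|\beta_1|+|\beta_2|\leq r-1$. By \eqref{I3} and Proposition \ref{prop:K}, their $L^2$ norm is at most $C_r\lambda^{-2\sigma}\ell\,\mathcal E_r$.

\emph{Terms with all derivatives on one factor.} For $\beta\neq0$ these add up to $D\hat{\mathcal P}(\hat U)u$, which is at most $(\kappa-4)|u|$ pointwise. For $\beta=0$ we have $|\hat{\mathcal P}(\hat U)|\leq(\kappa-4)|\hat U|$, since $\hat{\mathcal P}(0)=0$. This constant does not depend on $r$.

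\emph{Terms with at least two differentiated factors.} These have the form
\[
\partial^{\beta_1}(\partial\hat U)*\partial^{\beta_2}(\partial\hat U)\qquad\text{or}\qquad
\partial^{\beta_1}(\partial\hat U)*\partial^{\beta_2}(\partial\hat U)*\partial^{\beta_3}\hat U,
\]
with $\sum|\beta_l|\leq r-2$. By \eqref{I3}, their $L^2$ norm is at most $C_r(\ell\,\mathcal E_{r-1}+\ell^2\mathcal E_{r-2})$. Since $\mathcal E_0\leq C$, inequality \eqref{I2} and Young's inequality give, for $j=1,2$,
\[
C_r\ell^j\mathcal E_{r-j}\leq C_r'\ell^j\mathcal E_r^{1-j/r}\leq\mathcal E_r+C_r''\ell^r .
\]

Summing over $\beta$, we obtain
\[
\frac{d}{d\tau}\mathcal E_r\leq\big(\kappa-1+C_r\lambda^{-2\sigma}\ell\big)\mathcal E_r+C_r\ell^r .
\]
The choice of $s$ ensures $\int_0^\infty\lambda^{-2\sigma}\ell\,d\tau\leq C\eps^\sigma$. Gr\"onwall's inequality now gives \eqref{energy}.

For $r=s$ we have $\mathcal E_s(0)\leq\eps^{-2}$ and $s/(s-n)\leq2$. Hence
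\[
\|U\|_{H^s}\leq\mathcal E_s\leq C\eps^{-2}e^{(\kappa-1)\tau}\leq C\lambda^{\kappa-1}\leq C\eps\lambda^\kappa .\qedhere
\]
\end{proof}

\subsection{Global existence and the nature of the singularity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Existence and uniqueness.} The difference of two solutions satisfies a linear system with the principal part of one of them. So the energy identity above gives uniqueness whenever one solution obeys \eqref{boot}.

Let $\tau_*$ be the supremum of the times up to which a solution exists and satisfies \eqref{boot}. It is positive by Proposition \ref{prop:local}(ii). Suppose that it is finite. By \eqref{energy}, all spatial derivatives of $U$ are bounded on $\mathcal D_{\tau_*}$, so the solution extends by Proposition \ref{prop:local}(iii). Propositions \ref{prop:K}--\ref{prop:energy} improve all three inequalities in \eqref{boot}, so these persist beyond $\tau_*$. This is a contradiction.

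On a closed manifold, take the maximal solution on $[0,\tau_*)\times\Sigma$. The same continuity argument gives \eqref{boot} and \eqref{energy} on $\mathcal D_{\tau_*}$ in each chart. The balls $\mathcal B_1$ cover $\Sigma$, so $\tau_*=\infty$ by Proposition \ref{prop:local}(iii).

\emph{(a)} From now on constants may depend on the solution. The rate in \eqref{energy} is the same for all $r$. Applying \eqref{I1} with $r$ large, we find for all $j$ and all $\delta>0$
\[
\|V\|_{C^j}\leq C_{j,\delta}e^{\delta\tau},\qquad \|Z\|_{C^j}\leq C_{j,\delta}e^{(\delta-3\sigma)\tau}.
\]
Thus every error term satisfies $\|\mathcal F\|_{C^j}\leq C_je^{-2\sigma\tau}$. By \eqref{lead}, $\Psi$ converges at this rate to some $\Psi_\infty$ in every $C^j(\mathcal B_1)$.

The matrix $e^{\tau S_\infty}$ is orthogonal, so by Duhamel's formula its spatial derivatives grow polynomially in $\tau$. Therefore
\[
\dt\big(e^{\tau S_\infty}Ke^{-\tau S_\infty}\big)=e^{\tau S_\infty}\big(\mathcal F-[S-S_\infty,K]\big)e^{-\tau S_\infty}
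\]
is $O(e^{-3\sigma\tau/2})$ in every $C^j$. Integrating defines $K_\infty$ and gives the stated estimate.

Since $e^{\tau S_\infty}Me^{-\tau S_\infty}\to K_\infty+S_\infty$, the bound on the gap passes to the limit. Then $\tr K_\infty>0$ by Lemma \ref{lem:gap}(i), and $|K_\infty|=\tr K_\infty$ by \eqref{lead}.

\emph{(b)} The Gauss and Codazzi equations give
\[
N^2R_{IJLP}=K_{IL}K_{JP}-K_{IP}K_{JL}+\mathcal F,\qquad N^2R_{0IJL}=\mathcal F .
\]
From $R_{IJ}=-R_{0I0J}+R_{LILJ}$ and \eqref{RicLead} we get
\[
N^2R_{0I0J}=\big((\tr K)K-K^2-[S,K]\big)_{IJ}+\mathcal F .
\]
The matrix $[S,K]$ is orthogonal to every polynomial in $K$. So $N^4R_{abcd}R^{abcd}$ converges uniformly to
\[
2\big(|K_\infty|^4-\tr K_\infty^4\big)+4\big|(\tr K_\infty)K_\infty-K_\infty^2\big|^2+4\big|[S_\infty,K_\infty]\big|^2 .
\]
All three terms are nonnegative. If they all vanish at a point, then $K_\infty=(\tr K_\infty)vv^T$ for a unit vector $v$, and $S_\infty v=0$. Then $\mathcal L_1(K_\infty+S_\infty)v=0$, contradicting Lemma \ref{lem:gap}(i). So the limit is positive. Since $N\to0$ uniformly, the Kretschmann scalar tends to $+\infty$.

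\emph{(c)} Along a causal curve, $|dx/d\tau|\leq\lambda^{-3\sigma}$. The integral of this bound is less than $1/2$ for small $\eps$, which proves the first assertions.

Write the future-directed tangent of an affinely parametrised causal geodesic as $w(e_0+v^Ie_I)$, with $w>0$ and $|v|\leq1$. Its affine length is $\int(N/w)\,d\tau$. The geodesic equation and \eqref{transport} give, along the geodesic,
\[
\frac{d}{d\tau}\log w=K(v,v)+A_Iv^I,\qquad \frac d{d\tau}\log N=-\tr K-A_Iv^I .
\]
The relation $|K_\infty|=\tr K_\infty$ implies that each eigenvalue of $K_\infty$ is at least $-(1-\frac2n)\tr K_\infty$. Hence
\[
\frac d{d\tau}\log\frac Nw\leq-\frac2n\min_{\mathcal B_1}\tr K_\infty+o(1),
\]
and the affine length is finite.

\emph{(d)} The slices are compact and $\tau$ is a time function, so the solution is globally hyperbolic. In a $C^2$ extension to the past, some past-directed timelike curve would leave the solution at a point where the Kretschmann scalar is finite. This contradicts (b) and (c).
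\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
With $\tau=-\log t$ and $N=t$, the solution \eqref{BI} is in the gauge \eqref{gauge}. Its variables $U$ are spatially constant and bounded, and $\gap(M)$ is constant. We have $\Omega=B=0$, and $E=t^St^{\mathrm{Id}-M}\to0$ by Lemma \ref{lem:gap}(i). Fix suitable $\sigma$, $\Delta_\star$ and an atlas. Then the data on some slice $\tau=\tau_0$ are admissible with $\eps=\eps_\star$.

For nearby data at $\tau=0$, choose a nearby orthonormal frame and $N=1$. By Cauchy stability for symmetric hyperbolic systems, \eqref{SH} has a smooth solution on $[0,\tau_0]\times\mathbb T^n$ which is close to the background in $H^s$. By uniqueness for \eqref{SH} and Proposition \ref{prop:local}, it comes from a solution of \eqref{ED}. The inequalities \eqref{adm} are strict, so Theorem \ref{thm:main} applies at $\tau_0$.
\end{proof}

\subsection{Construction of admissible data}

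\begin{proof}[Proof of Theorem \ref{thm:data}]
Principal $SU(2)$-bundles over three-manifolds are trivial, so every spin structure in dimension three comes from a global frame. The conditions \eqref{adm} are open, so it suffices to construct one admissible data set without conformal Killing fields.

Every closed manifold of dimension at least three has a metric $h$ with negative Ricci curvature \cite{Loh}. Such a metric has no nonzero conformal Killing field \cite{YB}. Fix $h$ and a global orthonormal spin frame. Let $K_\circ,\Psi_\circ$ have the constant components given by Lemma \ref{lem:gap}(ii), and put $\Theta_\circ=K_\circ-\frac1n\mathrm{Id}$. Fix $\sigma$ and $\Delta_\star$ so that the first two conditions of \eqref{adm} hold for this pair. Let $s,\eps_\star$ be given by Theorem \ref{thm:main}.

\smallskip\noindent\emph{Step 1: the momentum constraint.}
We find a smooth trace-free symmetric tensor $\Theta$ and a smooth spinor $\Psi_1$, arbitrarily close in $C^0$ to $\Theta_\circ$ and $\Psi_\circ$, such that $\dv\Theta=\mathcal J(\Psi_1)$.

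For a complex function $f$, Lemma \ref{lem:T} gives
\begin{equation}\label{Jf}
\mathcal J_I(f\Psi_\circ)=|f|^2\mathcal J_I(\Psi_\circ)-|\Psi_\circ|^2\Im(\bar f\,e_If)-\mathsf S(\Psi_\circ)_{IJ}\,e_J|f|^2 .
\end{equation}
Write
\begin{equation}\label{decomp}
|\Psi_\circ|^{-2}\big(\mathcal J(\Psi_\circ)-\dv\Theta_\circ\big)=\sum_la_l^2\,dy_l
\end{equation}
as a finite sum, with $a_l,y_l$ smooth and real, and $dy_l\neq0$ on the support of $a_l$. To do so, take a partition of unity $\sum\chi^2=1$ subordinate to charts. For each coordinate $y$ with coefficient $b$, and a large constant $c$, use
\[
\chi^2b\,dy=\chi^2(b+c)\,dy+\chi^2c\,d(-y).
\]
Now replace $(a_l,y_l)$ by $(c_l^{-1/2}a_l,c_ly_l)$ with rapidly increasing constants $c_l$. This preserves \eqref{decomp} and ensures that $dy_l\neq dy_{l'}$ on the support of $a_la_{l'}$ for $l\neq l'$.

For large $\nu$, let
\[
f_\nu=1+\nu^{-1/2}\sum_la_le^{i\nu y_l}.
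\]
Then $f_\nu\to1$ uniformly, and
\[
\bar f_\nu\,df_\nu=i\sum_la_l^2dy_l+i\nu^{1/2}\sum_la_le^{i\nu y_l}dy_l
+i\sum_{l\neq l'}a_la_{l'}e^{i\nu(y_{l'}-y_l)}dy_{l'}+O(\nu^{-1/2}),
\]
with a uniform remainder.

Fix $p>4n$. If $b$ is smooth and $dy\neq0$ on its support, then $be^{i\nu y}$ is $O(1)$ in $L^p$. Integration by parts shows that it is $O(\nu^{-1})$ in $W^{-1,p}$. By interpolation, it is $O(\nu^{-3/4})$ in the Bessel potential space $W^{-3/4,p}$. Since $d|f|^2=2\Re(\bar f\,df)$, equations \eqref{Jf} and \eqref{decomp} give
\[
\mathcal J(f_\nu\Psi_\circ)-\dv\Theta_\circ\longrightarrow0\quad\text{in }W^{-3/4,p}.
\]

Let $\mathbb L$ be the conformal Killing operator. The operator $\dv\mathbb L$ is elliptic and self-adjoint, and its kernel is trivial. So it is an isomorphism from $W^{5/4,p}$ to $W^{-3/4,p}$. Let $X_\nu$ be the smooth solution of
\[
\dv\mathbb LX_\nu=\mathcal J(f_\nu\Psi_\circ)-\dv\Theta_\circ .
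\]
Then $\mathbb LX_\nu\to0$ in $W^{1/4,p}\subset C^0$. We take $\Theta=\Theta_\circ+\mathbb LX_\nu$ and $\Psi_1=f_\nu\Psi_\circ$, for a large $\nu$ which is fixed from now on.

\smallskip\noindent\emph{Step 2: the Hamiltonian constraint.}
For a function $u>0$ and a small constant $t>0$, define data by their components in the frame $e_I'=u^{-1}e_I$:
\[
h'=u^2h,\qquad k'=t^{-1}\big(\tfrac1n\mathrm{Id}+u^{-n}\Theta\big),\qquad \psi'=t^{-1/2}u^{-n/2}\Psi_1 .
\]
Write $z_I=e_I\log u$ and $S_1=\mathsf S(\Psi_1)$. The conformal change of the connection gives
\[
D_I'(u^{-n/2}\Psi_1)=u^{-n/2-1}\Big(D_I-\tfrac n2z_I+\tfrac14z_J[\alpha^I,\alpha^J]\Big)\Psi_1 .
\]
Consequently,
\begin{align*}
\Im(\psi'^\dagger D_I'\psi')&=t^{-1}u^{-n-1}\big(\Im(\Psi_1^\dagger D_I\Psi_1)+2(S_1)_{IJ}z_J\big),\\
D'_J\mathsf S(\psi')_{IJ}&=t^{-1}u^{-n-1}\big(D_J(S_1)_{IJ}-2(S_1)_{IJ}z_J\big),\\
\Im(\psi'^\dagger\alpha^ID_I'\psi')&=t^{-1}u^{-n-1}\Im(\Psi_1^\dagger\alpha^ID_I\Psi_1).
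\end{align*}
Also $(\dv' k')_I=t^{-1}u^{-n-1}(\dv\Theta)_I$, and $\tr k'=1/t$ is constant. So the momentum constraint holds for every $u$.

The Hamiltonian constraint becomes
\[
t^2R_{h'}+\tfrac{n-1}n-u^{-2n}|\Theta|^2
=2t\big(u^{-n-1}\Im(\Psi_1^\dagger\alpha^ID_I\Psi_1)-mu^{-n}\bar\Psi_1\Psi_1\big)+2\Lambda t^2 .
\]
With $u=\phi^{2/(n-2)}$, it has the form
\[
-\tfrac{4(n-1)}{n-2}t^2\Delta_h\phi+G(x,\phi)=t\,G_1(t,x,\phi),\qquad
G=\phi^{\frac{n+2}{n-2}}\Big(\tfrac{n-1}n-\phi^{-\frac{4n}{n-2}}|\Theta|^2\Big),
\]
where $G_1$ is smooth for $\phi>0$ and $t\geq0$. Since $|\Theta|^2$ is close to $\frac{n-1}n$, the function $G$ has a smooth zero $\phi_0(x)$, uniformly close to $1$. At this zero, $G_\phi:=\partial_\phi G(x,\phi_0)>0$.

The operator $L_t=-\frac{4(n-1)}{n-2}t^2\Delta_h+G_\phi$ is invertible, and $L_t^{-1}$ is bounded on each $H^r$ uniformly for $0<t\leq1$. For $r=0$ this follows from positivity. For larger $r$, pair $L_tv$ with $(1-\Delta_h)^rv$. The Laplacian term has a good sign, so
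\[
\|v\|_{H^r}\leq C_r\big(\|L_tv\|_{H^r}+\|v\|_{H^{r-1}}\big),
\]
and the claim follows by induction.

For $\phi=\phi_0+v$, the equation reads
\[
v=L_t^{-1}\Big(t\,G_1(t,\cdot,\phi_0+v)+\tfrac{4(n-1)}{n-2}t^2\Delta_h\phi_0-\big(G(\cdot,\phi_0+v)-G_\phi v\big)\Big).
\]
The last term is quadratic in $v$. For small $t$, the right-hand side is therefore a contraction on a ball of radius $Ct$ in $H^{s+1}$. Its fixed point gives a positive solution $\phi$, which is smooth by elliptic regularity.

\smallskip\noindent\emph{Step 3: admissibility.}
Take the constant lapse $N=t$. Then $K=\frac1n\mathrm{Id}+u^{-n}\Theta$ and $\Psi=u^{-n/2}\Psi_1$. These are uniformly close to $K_\circ$ and $\Psi_\circ$, provided $\nu$ was chosen large and $t$ is small. So the first two conditions of \eqref{adm} hold.

In a fixed finite atlas, $|Z|\leq Ct$ and $\|U\|_{H^s}\leq C$, with $C$ independent of $t$. Choose $\eps\leq\eps_\star$ with $\eps^{-1}>C$, and then $t<\eps/C$. The data are admissible. Finally, $h'$ is conformal to $h$, so it has no nonzero conformal Killing field.
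\end{proof}

\appendix
\section{Equations}\label{app}

We prove Proposition \ref{prop:eq}. Put $a_I=e_I\log N$. In the gauge \eqref{gauge},
\[
\nabla_{e_0}e_0=a_Ie_I,\quad \nabla_{e_0}e_I=a_Ie_0,\quad \nabla_{e_I}e_0=k_{IJ}e_J,\quad
\nabla_{e_I}e_J=k_{IJ}e_0+\omega_{IJL}e_L .
\]

\subsection{The frame and the connection}
These relations and the harmonic condition give $[\dt,e_I]=K_{IJ}e_J$ and $\dt N=-(\tr K)N$. The equation for $E$ follows, and differentiating $A_I=e_IN$ gives
\[
\dt A_I=K_{IJ}A_J-(\tr K)A_I-E_I\tr K .
\]
Differentiating $[e_I,e_J]=N^{-1}\mathsf C_{IJL}e_L$ in $\tau$ gives
\[
\dt\mathsf C_{IJL}=(\mathcal L_2(K)\mathsf C)_{IJL}+E_IK_{JL}-E_JK_{IL}.
\]
This proves \eqref{transport}. The Koszul formula $\Omega_{IJL}=\frac12(\mathsf C_{IJL}-\mathsf C_{JLI}+\mathsf C_{LIJ})$ yields
\begin{equation}\label{eqO}
\dt\Omega_{IJL}=E_LK_{IJ}-E_JK_{IL}+K*\Omega .
\end{equation}

\subsection{The Einstein equations}
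The standard $n+1$ identities are
\begin{equation}\label{ADM}
R_{IJ}=e_0k_{IJ}+\theta k_{IJ}+R^h_{IJ}-D_Ia_J-a_Ia_J,\qquad R_{0J}=D_Lk_{LJ}-e_J\theta,
\end{equation}
where $R^h_{IJ}=e_L\omega_{IJL}-e_I\omega_{LJL}+\omega*\omega$. Since $\dt K=-N^2(e_0k+\theta k)$, the symmetrised first identity gives
\begin{equation}\label{eqK}
\dt K_{IJ}=E_L\Omega_{(IJ)L}-E_{(I}B_{J)}+(\Omega,B)*(\Omega,B)-N^2R_{IJ}.
\end{equation}
The equations for $A$ and $\Omega$ give $\dt B_J=E_LK_{LJ}-2E_J\tr K+K*(\Omega,B)$. We eliminate $E_J\tr K$ with the second identity in \eqref{ADM} and obtain
\begin{equation}\label{eqB}
\dt B_J=-E_LK_{LJ}+K*(\Omega,B)+2N^2R_{0J}.
\end{equation}
In these equations we substitute $N^2R_{ab}=\Psi*Y+\frac{2\Lambda}{n-1}N^2\eta_{ab}$, which is \eqref{Ric}.

\subsection{The spinor and its derivative}
We have $\nabla_0\psi=e_0\psi+\frac12a_I\alpha^I\psi$. Together with \eqref{Ups}, this turns the Dirac equation into
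\begin{equation}\label{eqPsi}
\dt\Psi=\alpha^IE_I\Psi-\tfrac14\Omega_{IJL}\alpha^I\alpha^J\alpha^L\Psi-mN\gamma_0\Psi .
\end{equation}
The terms in $\theta$ and $a_I$ cancel against the derivatives of $N^{1/2}$. Multiplying \eqref{free} by $N^{5/2}\gamma_0$ gives
\begin{equation}\label{eqY}
\dt Y_b=\alpha^IE_IY_b+(N,K,\Omega,B)*Y-\tfrac12N^2R_{bc}\gamma_0\gamma^c\Psi ,
\end{equation}
with the same substitution for $N^2R_{bc}$.

The equations for $N$ and $E$, together with \eqref{eqO} and \eqref{eqK}--\eqref{eqY}, form the system \eqref{SH}. On the block $(K,\Omega,B)$,
\[
\langle U,\mathbb A^LU'\rangle=K_{IJ}\Omega'_{IJL}+\Omega_{IJL}K'_{IJ}-K_{LJ}B'_J-B_JK'_{LJ},
\]
which is symmetric in $U$ and $U'$. On $\Psi$ and $Y$, the matrix $\mathbb A^L$ is the Hermitian matrix $\alpha^L$. This proves (i).

\subsection{The leading terms}
The quantity
\[
N^{3/2}D_I\psi=E_I\Psi-\tfrac12A_I\Psi-\tfrac14\Omega_{IJL}\alpha^J\alpha^L\Psi
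\]
is an error term. So \eqref{Ups} gives $Y_I=\frac12K_{IJ}\alpha^J\Psi+\mathcal F$ and $Y_0=-\frac12(\tr K)\Psi+\mathcal F$. By Lemma \ref{lem:T}, equation \eqref{Ric} and $\tr_gT=m\bar\psi\psi$,
\begin{equation}\label{RicLead}
N^2R_{IJ}=[S,K]_{IJ}+\mathcal F,\qquad N^2\mu(\psi)=\mathcal F .
\end{equation}
The other terms on the right of \eqref{eqK}, all terms on the right of \eqref{eqPsi}, and $N^2R_h$ are error terms. With the first constraint in \eqref{con}, this proves \eqref{lead}. \qed

\end{document}
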